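\documentclass[12pt,a4paper]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\V}{\mathcal V}
\newcommand{\Sel}{\mathcal C}
\newcommand{\q}{\mathfrak q}
\newcommand{\rr}{\mathfrak r}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\fr}{fr}

\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Question}{Question}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}

\begin{document}

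\title{On virtually pro-$p$ Galois groups over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be any prime. We prove that every finitely generated virtually pro-$p$ group, and in particular every compact $p$-adic Lie group, is the Galois group of an extension of a number field unramified outside $p$. More generally, an embedding problem over a finite Galois extension of number fields, with finitely generated pro-$p$ kernel, has a proper solution after a finite base change, and finitely many local restrictions can be prescribed. It follows that every $p$-adic Lie extension of a finite extension of $\Q_\ell$ is a localization of an extension of a number field with the same Galois group.
\end{abstract}

\maketitle

Let $p$ be a prime. Any finite group is a Galois group over some number field: one embeds it in a symmetric group and takes a fixed field. This argument fails for infinite profinite groups, because the fixed field of a subgroup of infinite index is not a number field. This paper concerns the following problem.

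\begin{Question}
Is every compact $p$-adic Lie group, or more generally every finitely generated virtually pro-$p$ group, a Galois group over some number field?
\end{Question}

Here is what was known.

$-$ The answer is yes for pro-$p$ groups. Recall that a number field is $p$-rational if its maximal pro-$p$ extension unramified outside $p$ has free pro-$p$ Galois group. A $p$-rational imaginary quadratic field gives a free group of rank two, and its open subgroups have arbitrarily large rank. See Greenberg \cite{Gr} and Maire \cite{Ma}.

$-$ The same method treats $N\rtimes\Delta$, with $N$ pro-$p$ and $|\Delta|$ prime to $p$, provided one has a suitable $p$-rational field with an action of $\Delta$. Already for cyclic $\Delta$, the realizations of Hajir and Maire \cite{HM} depend in general on a conjecture asserting that such fields exist.

$-$ Many constructions give representations with large image in a reductive group; see \cite{Gr,Ka,FKP,Ma} and the recent papers \cite{LM,Ray}. They either determine the image only up to finite index, or make hypotheses on $p$ and on the residual image.

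$-$ Hajir, Larsen, Maire and Ramakrishna \cite{HLMR} realize the stably inertially generated pro-$p$ groups, such as congruence subgroups of $\SL_n(\Z_p)$, over any number field not containing $\mu_p$. They allow tame ramification at infinitely many primes.

$-$ For finite groups one can also prescribe finitely many completions, by a theorem of Moret-Bailly \cite{MB}; see Calegari \cite[Proposition 3.2]{Ca}.

\medskip

We answer the question for all $p$, including $p=2$.

\begin{Theorem}\label{thmA}
Let $G$ be a finitely generated virtually pro-$p$ group. There exist a number field $K$ and a Galois extension $K_\infty/K$, unramified outside $p$, with $\Gal(K_\infty/K)\cong G$.
\end{Theorem}

Conversely, by class field theory, a virtually pro-$p$ Galois group of a finitely ramified extension of a number field is finitely generated. So Theorem \ref{thmA} characterizes these groups. It applies to every compact $p$-adic Lie group \cite[Chapter 8]{DDMS}, for instance to $\GL_n(\Z_p)$, to $E_8(\Z_p)$, and to the unit group of the maximal order of a $p$-adic division algebra.

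Theorem \ref{thmA} is a special case of our main result.

\begin{Theorem}\label{thmB}
Let $1\to N\to G\to\Gamma\to1$ be an exact sequence of profinite groups, with $\Gamma$ finite and $N$ finitely generated pro-$p$. Let $k$ be a number field and $\bar\rho:G_k\to\Gamma$ a surjection. Let $T_0$ be a finite set of finite places of $k$, and for $v\in T_0$ let $\varphi_v:G_{k_v}\to G$ lift $\bar\rho|_{G_{k_v}}$. Then there exist a totally imaginary finite extension $K/k$ and a surjection $\rho:G_K\to G$ lifting $\bar\rho|_{G_K}$ such that:
\begin{enumerate}
\item[$(i)$] each $v\in T_0$ lies below a place $w$ of $K$ with $K_w=k_v$ and with $\rho|_{G_{K_w}}$ conjugate to $\varphi_v$;
\item[$(ii)$] $\rho$ is unramified outside the places above $p$ and $T_0$.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{corC}
Let $\ell$ be a prime, possibly $p$, and let $F/\Q_\ell$ be finite. Let $F_\infty/F$ be a Galois extension with virtually pro-$p$ group $G$. There exist a number field $K$, a place $w$ with $K_w=F$, and a Galois extension $K_\infty/K$ unramified outside $p\ell$, such that $K_\infty K_w=F_\infty$ and the decomposition group at $w$ is all of $\Gal(K_\infty/K)\cong G$.
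\end{Corollary}

For finite $G$ this is a familiar consequence of Krasner's lemma.

\medskip

Let us describe the proof. As in the Scholz--Reichardt method we lift $\bar\rho$ one layer at a time, following local lifts fixed in advance; we borrow from \cite{HLMR} the name \emph{local plans} for these. We cannot remove obstructions by letting $\rho$ ramify at new tame primes, since a free pro-$p$ extension, for example, admits no tame ramification. We put the auxiliary primes in the base change instead. We do not make the obstruction group vanish. We construct arbitrarily large elementary abelian $p$-extensions in which its dimension stays constant. Then every obstruction is a cup product with the first layer of $\rho$, and can be removed by correcting the preceding lift. No further base change is needed from that point on.

Several ingredients have precedents. The constancy of class groups in $p$-extensions is exploited by Fukuda \cite{Fu} and Ozaki \cite{Oz}, and \cite{Oz,HMR} obtain it from free submodules of unit groups. Schmidt \cite{Sc} uses auxiliary primes to make cup products surjective. Earlier lifts are corrected in \cite{FKP}. Our final selection among many cohomology classes is a linear form of Shafarevich's shrinking \cite[IX, \S6]{NSW}.

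The obstruction group is computed in \S\ref{s1}. The base changes are built in \S\ref{s2}, whose main step is Proposition \ref{step}. In \S\ref{s3} we carry out the lifting and prove the three results.

\vskip1em
{\bf Notations.} Homomorphisms and cochains are continuous, subgroups are closed, and generation is topological.

$\bullet$ $\dim$ is dimension over $\F_p$, and $X^*$ is the dual of an $\F_p$-vector space $X$.

$\bullet$ For a field $F$, $G_F$ is its absolute Galois group and $F^\times/p:=F^\times/F^{\times p}$. For a local field $F_v\supset\mu_p$, the Hilbert symbol of exponent $p$ is $(\,,)_v$.

$\bullet$ For a number field $F$ and a finite set $\Sigma$ of finite places, $G_{F,\Sigma}$ is the Galois group of the maximal extension unramified outside $\Sigma$, and $\Cl_\Sigma(F)$ is the $\Sigma$-class group. The places above $\Sigma$ in an extension $F'$ are denoted by $\Sigma_{F'}$, or simply $\Sigma$.

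$\bullet$ For a pro-$p$ group $N$ put $P_1=N$ and $P_{n+1}=P_n^p[N,P_n]$. Put $\bar N=N/P_2$.

\section{Cohomology with local conditions}\label{s1}

\subsection{Marked fields}

We recall some standard consequences of global duality; see \cite[VIII, \S\S3, 6, 7]{NSW}.

\begin{prop}\label{PT}
Let $F$ be a totally imaginary number field, $\Sigma$ a finite set of finite places containing those above $p$, and $X$ a finite $p$-primary $G_{F,\Sigma}$-module.
\begin{enumerate}
\item[$(i)$] The groups $H^i=H^i(G_{F,\Sigma},X)$ are finite and vanish for $i\geq3$. If $pX=0$, then $\dim H^1=\dim H^0+\dim H^2+\frac12[F:\Q]\dim X$.
\item[$(ii)$] For $\Sigma'\subsetneq\Sigma$, the map $H^2(G_{F,\Sigma},X)\to\bigoplus_{v\in\Sigma'}H^2(G_{F_v},X)$ is onto.
\item[$(iii)$] Suppose $\mu_p\subset F$. Then $H^1(G_{F,\Sigma},\mu_p)$ consists of the $x\in F^\times/p$ with $p\mid\ord_v x$ for $v\notin\Sigma$. Its map to $\bigoplus_{v\in\Sigma}F_v^\times/p$ has kernel of dimension $\dim\Cl_\Sigma(F)/p$, and the image is its own orthogonal complement for the product of the Hilbert symbols. Moreover
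$$\dim H^2(G_{F,\Sigma},\F_p)=\dim\Cl_\Sigma(F)/p+|\Sigma|-1.$$
\end{enumerate}
\end{prop}

In \S\S\ref{s1} and \ref{s2} we fix a Galois extension of number fields $L/k$ with $\mu_{2p}\subset L$. Its group is $\Gamma$, of order $e$. Note that $-1$ is a $p$th power in $L$. We fix an isomorphism $\mu_p\cong\F_p$ over $L$.

\begin{defi}
A \emph{marked field} is a totally imaginary finite extension $K/k$, linearly disjoint from $L$, together with a finite set $T$ of finite places, such that:
\begin{itemize}
\item $E:=KL$ is unramified over $K$ outside $T$;
\item the set $U$ of places of $K$ above $p$ and not in $T$ is nonempty, and its members split completely in $E$.
\end{itemize}
We put $S=T\cup U$, $g=|U|$ and $t=\sum_{v\in T}[K_v:\Q_{\ell(v)}]$, where $\ell(v)$ is the residue characteristic.
\end{defi}

Let $K$ be marked. For a finite extension $F/E$ put $\V(F)=H^1(G_{F,S},\mu_p)\subset F^\times/p$. Let $\V_T(F)$ be the subgroup of classes that are trivial at every place above $T$, and $\Sel(F)$ the subgroup of classes that are trivial at every place above $U$. Put $c(F)=\dim\Sel(F)$. Since $\dim F_v^\times/p\leq[F_v:\Q_{\ell(v)}]+2$, we have
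\begin{equation}\label{Tbound}
\sum_{v\in T_F}\dim F_v^\times/p\leq3t[F:K].
\end{equation}

\subsection{The obstruction group}

Let $F/K$ be finite, and let $X$ be a finitely generated $\Z_p$-module with an action of $G_{F,S}$. Let $H^i_T(F,X)$ be the cohomology of the shifted cone of the restriction map $C^\bullet(G_{F,S},X)\to\bigoplus_{v\in T_F}C^\bullet(G_{F_v},X)$. There is an exact sequence
\begin{equation}\label{les}
\cdots\to\bigoplus_{v\in T_F}H^{i-1}(G_{F_v},X)\to H^i_T(F,X)\to H^i(G_{F,S},X)\to\bigoplus_{v\in T_F}H^i(G_{F_v},X)\to\cdots.
\end{equation}
These groups are finitely generated over $\Z_p$. They have long exact sequences in $X$, satisfy Shapiro's lemma, and admit cup products with $H^\bullet(G_{F,S},-)$. Put
$$h(F)=\dim H^2_T(F,\F_p).$$

\begin{lemm}\label{obs}
$(i)$ The functor $H^2_T(F,-)$ is right exact on finite modules.

$(ii)$ If $F\supset E$, then $h(F)=c(F)+|U_F|-1$.

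$(iii)$ The cokernel of $H^1_T(F,\Z_p)\to H^1_T(F,\F_p)$ has dimension at most $h(F)$.
\end{lemm}

\begin{proof}
$(i)$ As $U\neq\emptyset$, Proposition \ref{PT} and \eqref{les} give $H^3_T(F,X)=0$ for finite $X$.

$(ii)$ Put $s=\dim\Cl_S(F)/p$. By Proposition \ref{PT}, the kernel of restriction to $T_F$ on $H^2(G_{F,S},\F_p)$ has dimension $s+|U_F|-1$. The cokernel of restriction to $T_F$ on $H^1$ is dual to the image of $\Sel(F)$ in $\bigoplus_{v\in T_F}F_v^\times/p$, which has dimension $c(F)-s$. Now use \eqref{les}.

$(iii)$ The cokernel is $H^2_T(F,\Z_p)[p]$. Its dimension is at most that of $H^2_T(F,\Z_p)/p$, which embeds in $H^2_T(F,\F_p)$.
\end{proof}

\begin{lemm}\label{const}
Let $F'/F$ be an elementary abelian $p$-extension unramified outside $S$, with group $W\neq0$, and let $\chi\in H^1(G_{F,S},W)$ be the projection. Then $h(F')\geq h(F)$. If equality holds, then
\begin{enumerate}
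\item[$(i)$] the map $H^1_T(F,\F_p)\to H^2_T(F,W)$, $x\mapsto\chi\cup x$, is onto;
\item[$(ii)$] the restriction $H^2_T(F,\F_p)\to H^2_T(F',\F_p)$ is zero.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $I$ be the augmentation ideal of $\F_p[W]$. Corestriction factors as
$$H^2_T(F',\F_p)=H^2_T(F,\F_p[W])\to H^2_T(F,\F_p[W]/I^2)\to H^2_T(F,\F_p).$$
Both arrows are onto by Lemma \ref{obs}, so both are bijective if $h(F')=h(F)$. In that case the connecting map $H^1_T(F,\F_p)\to H^2_T(F,I/I^2)$ is onto. Since $I/I^2=W$ and this map is, up to sign, cup product with $\chi$, we get $(i)$. Restriction followed by corestriction is multiplication by $|W|$, which gives $(ii)$.
\end{proof}

\subsection{Free submodules}

For a finite $\F_p[\Gamma]$-module $X$, let $\fr(X)$ be the largest rank of a free submodule. Recall that free $\F_p[\Gamma]$-modules are injective.

\begin{lemm}\label{free}
Let $X'\subset X$ be finite $\F_p[\Gamma]$-modules.

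$(i)$ We have $\fr(X')\geq\fr(X)-\dim X/X'$.

$(ii)$ Some free submodule of $X$ of rank at least $\fr(X)-\dim X'$ meets $X'$ trivially.

$(iii)$ For a marked field $K$, we have $\fr(\V_T(E))\geq\frac12[K:\Q]-eb-3et$, where $b=1+e^2+c(E)+e(g+t)$.
\end{lemm}

\begin{proof}
In $(i)$ and $(ii)$ we may assume that $X$ is free. For $(i)$, write $X=\Pi\oplus\Pi'$, where $\Pi$ is a projective cover of $X/X'$ and $\Pi'\subset X'$. As $\Pi$ is a summand of $\F_p[\Gamma]^{\dim X/X'}$, the Krull--Schmidt theorem gives the bound for $\fr(\Pi')$. For $(ii)$, argue in the same way with $\Pi$ an injective hull of $X'$.

$(iii)$ Put $r=\frac12[K:\Q]$. Let $Z$ be a simple module and $Z^\vee=\Hom(Z,\mu_p)$. Since $Z^\vee$ is a quotient of $\F_p[\Gamma]$, Proposition \ref{PT} gives
$$\dim H^2(G_{K,S},Z^\vee)\leq\dim H^2(G_{E,S},\F_p)\leq c(E)+e(g+t).$$
We have $\Hom_\Gamma(Z,\V(E))=H^1(G_{E,S},Z^\vee)^\Gamma$. By inflation--restriction and Proposition \ref{PT}$(i)$, its dimension is at most
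$$\dim H^1(G_{K,S},Z^\vee)+\dim H^2(\Gamma,Z^\vee)\leq(r+b)\dim Z.$$
So the socle of $\V(E)$ embeds in $\F_p[\Gamma]^{r+b}$, and by injectivity so does $\V(E)$. As $\dim\V(E)\geq re$, the codimension is at most $eb$. By \eqref{Tbound}, $\V_T(E)$ has codimension at most $3et$ in $\V(E)$. Now apply $(i)$.
\end{proof}

\section{Base changes with constant obstruction group}\label{s2}

\subsection{Radical base changes}

Let $K$ be marked. Call a finite extension $K'/K$ \emph{admissible} if it is linearly disjoint from $E$, each $u\in U$ has only one place of $K'$ above it, and each $v\in T$ has a place $w$ above it with $K'_w=K_v$. We mark $K'$ by \emph{all} the places above $T$. Then $g$ is unchanged, while $t$ and the local degrees at $U$ are multiplied by $[K':K]$.

For each $u\in U$ fix a place of $E$ above it, and write $x_u\in K_u^\times/p$ for the class there of $x\in E^\times$. Prescribing $(\gamma x)_u$ for all $\gamma\in\Gamma$ amounts to prescribing the class of $x$ at all places above $u$. We call $x_1,\dots,x_j\in E^\times$ \emph{independent} if, for every $u\in U$, the $je$ classes $(\gamma x_i)_u$ are linearly independent.

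\begin{lemm}\label{radical}
Let $a,y_1,\dots,y_j$ be independent, and suppose that $a$ is a $p^\nu$th power at every place above $T$. Let $\Gamma$ act semilinearly on
$$E'=E[X_\gamma:\gamma\in\Gamma]/(X_\gamma^{p^\nu}-\gamma a)$$
by $\delta X_\gamma=X_{\delta\gamma}$. Then $K\{a,\nu\}:=(E')^\Gamma$ is an admissible field extension of $K$, its compositum with $L$ is $E'$, and $y_1,\dots,y_j$ are independent in $E'$.
\end{lemm}

\begin{proof}
Let $F\supset\mu_{2p}$ be a field of characteristic zero, and let $z,z_1,\dots,z_s$ be linearly independent in $F^\times/p$. Then $\sqrt[p]z,z_1,\dots,z_s$ are linearly independent in $F(\sqrt[p]z)^\times/p$. Indeed, taking norms shows that a relation cannot involve $\sqrt[p]z$, and Kummer theory excludes the other relations.

Applying this repeatedly, we find that $E'\otimes_EK_u$ is a field in which the classes $(\gamma y_i)_u$ remain linearly independent. Put $K'=(E')^\Gamma$. By Galois descent $E'=K'\otimes_KE$. So $K'$ is a field linearly disjoint from $E$, and $K'\otimes_KK_u$ is a field. Finally, for $v\in T$ choose a $p^\nu$th root $\alpha$ of $a$ in $E\otimes_KK_v$. The map $E'\to E\otimes_KK_v$, $X_\gamma\mapsto\gamma\alpha$, is equivariant, and so embeds $K'$ in $K_v$.
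\end{proof}

We produce the elements $a$ with the following form of Dirichlet's theorem.

\begin{lemm}\label{dirichlet}
Let $\Sigma$ be a finite set of finite places of $E$, and let $\Omega_v\subset E_v^\times$ be open and nonempty for $v\in\Sigma$. There are infinitely many primes $\rr$ of $E$, split over $K$, for which some $a\in E^\times$ lies in every $\Omega_v$ and has divisor $\rr$ away from $\Sigma$.
\end{lemm}

\begin{proof}
Choose $a_0$ in every $\Omega_v$ by weak approximation. Take $\rr$ unramified of degree one in the ray class of the prime-to-$\Sigma$ part of $(a_0)$, for a large modulus supported on $\Sigma$.
\end{proof}

\subsection{The first base change}

The following property will be carried through our induction.

\begin{defi}
Let $M\geq2ge$ be an integer. A marked field $K$ is \emph{$M$-good} if
\begin{enumerate}
\item[$(a)$] $\V_T(E)$ contains $M$ independent elements;
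\item[$(b)$] $[K_u:\Q_p]\geq3Me$ for all $u\in U$;
\item[$(c)$] $[K:\Q]\geq14e^3\big(M(c(E)+1)+t\big)$.
\end{enumerate}
\end{defi}

Let $T_0$ be a finite set of finite places of $k$. We say that $K$ is \emph{marked over $T_0$} if all places of $T$ lie above $T_0$, and each $v\in T_0$ lies below some $w\in T$ with $K_w=k_v$. Admissible extensions preserve this property.

\begin{prop}\label{start}
There is a field marked over $T_0$ that is $M$-good for some $M$.
\end{prop}

\begin{proof}
$\bullet$ \emph{A marked field of large degree.} Let $S_0$ consist of $T_0$, the places above $p$, and the finite places ramified in $L/k$. Let $n$ be a large multiple of $2e$. By weak approximation and Krasner's lemma there is a totally imaginary $K/k$ of degree $n$ such that $K\otimes_kk_v$ is:
\begin{itemize}
\item the product of $k_v^e$ and a field containing the completion of $L$, for $v\in T_0$;
\item a field containing the completion of $L$, for $v\in S_0\setminus T_0$;
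\item a field, for one further place $v$ that splits completely in $L$.
\end{itemize}
The last condition makes $K$ linearly disjoint from $L$. Let $T$ correspond to the factors of the algebras $k_v^e$. Then $K$ is marked over $T_0$, and $g$ and $t$ do not depend on $n$. Put $M=2ge$, and take $n$ so large that $(b)$ holds and
\begin{equation}\label{large}
[K:\Q]\geq14e^3\big(M(e(4t+1)+1)+t\big).
\end{equation}
We have no control of $c(E)$ at this point. We obtain it by a radical base change.

\smallskip

$\bullet$ \emph{Choice of local classes.} By weak approximation choose independent $y_1,\dots,y_M\in E^\times$ that are $p$th powers at $T_E$. Choose a finite $\Gamma$-stable set $\Sigma_0\supset U_E$ of finite places, disjoint from $T_E$, such that the $y_i$ are $(\Sigma_0\cup T)$-units and $\Cl_{\Sigma_0\cup T}(E)=0$. Let $\mathcal L$ be the image of $H^1(G_{E,\Sigma_0\cup T},\mu_p)$ in $\bigoplus_{v\in\Sigma_0\cup T}E_v^\times/p$, so that $\mathcal L^\perp=\mathcal L$.

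We choose nontrivial classes $\alpha_v\in E_v^\times/p$ for $v\in\Sigma_0$, one at a time, keeping $\mathcal L\cap\bigoplus_v\langle\alpha_v\rangle$ trivial. Let $w$ be the next place. Consider the elements of $\mathcal L$ that lie in the sum of $E_w^\times/p$ and the lines already chosen. Since $(\alpha_v,\alpha_v)_v=(\alpha_v,-1)_v=1$, their $w$-components form an isotropic, hence proper, subspace of $E_w^\times/p$. Any $\alpha_w$ outside this subspace will do.

A vector space is not a union of two proper subspaces, so at each step we may avoid one more. At $w\nmid p$ we avoid the unit classes. At a place $w$ above $u\in U$, we transport $E_w$ to $K_u$ by the appropriate element of $\Gamma$. We then avoid the span of the $(\gamma y_i)_u$ and of the transported classes already chosen above $u$; this span is proper by $(b)$.

Since $\mathcal L^\perp\cap\bigoplus_v\langle\alpha_v\rangle$ is trivial, the map
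\begin{equation}\label{onto}
\mathcal L\to\mu_p^{\Sigma_0},\qquad x\mapsto\big((\alpha_v,x)_v\big)_v,
\end{equation}
is onto. Fix $\nu\geq1$ with $p^\nu\geq|\Sigma_0|$. Lemma \ref{dirichlet} gives $a\in E^\times$ with class $\alpha_v$ at each $v\in\Sigma_0$, which is a $p^\nu$th power at $T_E$ and has divisor a split prime $\rr$ elsewhere. By construction $a,y_1,\dots,y_M$ are independent. Put $K'=K\{a,\nu\}$, $E'=K'L$ and $D=[K':K]$.

We claim that $K'$ is $M$-good. Condition $(b)$ is clear. The places of $\Sigma_0\setminus U_E$ ramify in $E(\sqrt[p]a)$, so $y_i\in\V_T(E')$, and $(a)$ follows from Lemma \ref{radical}.

\smallskip

$\bullet$ \emph{The bound for $c(E')$.} Put $\Sigma=\Sigma_0\cup T_E\cup\Gamma\rr$, so that $E'/E$ is unramified outside $\Sigma$. For $0\leq j\leq\nu$ let $E_j=E(a^{1/p^j})\subset E'$, with compatible roots, and let $h_j=\dim H^2(G_{E_j,\Sigma},\F_p)$. Let $r_j$ be the rank of cup product with the class of $a^{1/p^j}$, as a map $H^1(G_{E_j,\Sigma},\F_p)\to H^2(G_{E_j,\Sigma},\F_p)$.

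By \eqref{onto} we have $r_0\geq|\Sigma_0|$. The norm of $a^{1/p^{j+1}}$ to $E_j$ is $\pm a^{1/p^j}$, so the projection formula gives $r_{j+1}\geq r_j$.

Write $\F_p[\Gal(E_{j+1}/E_j)]=\F_p[\epsilon]/(\epsilon^p)$ and $Y=H^2(G_{E_{j+1},\Sigma},\F_p)$. By Shapiro's lemma and right exactness, $Y/\epsilon^iY=H^2(G_{E_j,\Sigma},\F_p[\epsilon]/(\epsilon^i))$ for $i\leq p$. Hence $\dim Y/\epsilon Y=h_j$ and $\dim\epsilon Y/\epsilon^2Y=h_j-r_j$. The later graded pieces of $Y$ are quotients of $\epsilon Y/\epsilon^2Y$. Therefore $h_{j+1}\leq h_j+(p-1)(h_j-|\Sigma_0|)$, that is,
$$h_{j+1}-|\Sigma_0|\leq p\,(h_j-|\Sigma_0|).$$
Now $h_0-|\Sigma_0|=|T_E|+e-1\leq et+e-1$ and $|\Sigma_0|\leq p^\nu$, so $h_\nu\leq p^\nu e(t+1)$.

The field $E'$ is reached from $E_\nu$ by cyclic steps of degree $p$. By the same filtration, each step multiplies $\dim H^2$ by at most $p$. Thus $\dim H^2(G_{E',\Sigma},\F_p)\leq De(t+1)$.

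Localize $\Sel(E')$ at $\Sigma_{E'}$. Its image is trivial above $U$, and has dimension at most one at each place outside $S$. Proposition \ref{PT}$(iii)$ and \eqref{Tbound} give
$$c(E')\leq\dim\Cl_\Sigma(E')/p+|\Sigma_{E'}|-1+3Det\leq De(4t+1).$$
Multiplying \eqref{large} by $D$ now gives $(c)$ for $K'$.
\end{proof}

\subsection{Stable families}

\begin{defi}
A \emph{stable family} of length $m$ for a marked field $K$ is an independent family $b_1,\dots,b_m\in\V_T(E)$ such that $h(E(\sqrt[p]B))=h(E)$, where $B\subset E^\times/p$ is the span of the $\gamma b_i$.
\end{defi}

\begin{prop}\label{step}
Let $K$ be $M$-good and put $m=\lfloor M/(ge)\rfloor\geq2$. There is an admissible $K_1/K$ that is $(M+1)$-good, satisfies $h(K_1L)=h(E)$, and has a stable family of length $m-1$.
\end{prop}

\begin{proof}
Write $\Sel=\Sel(E)$ and $c=c(E)$. Let $y_1,\dots,y_M$ be as in $(a)$, and let $Y$ be the span of their conjugates. Independence gives $Y\cap\Sel=0$. With $b$ as in Lemma \ref{free}, condition $(c)$ gives
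$$eb+3et+(c+Me)+mc\leq7e^3\big(M(c+1)+t\big)\leq\tfrac12[K:\Q].$$
By that lemma, $\V_T(E)$ has a free submodule $R$ of rank $mc$ meeting $\Sel\oplus Y$ trivially. Let $z_{ij}$ ($1\leq i\leq m$, $1\leq j\leq c$) be a basis of $R$.

\smallskip

$\bullet$ \emph{Classes above $p$.} Relabel $gem$ of the elements $y_1,\dots,y_M$ as $y_{u,\gamma,i}$, with $u\in U$, $\gamma\in\Gamma$ and $1\leq i\leq m$. Choose $\alpha_{u,\gamma,i}\in K_u^\times/p$ such that, for $\delta\in\Gamma$ and $y\in\{y_1,\dots,y_M\}$,
\begin{equation}\label{dual}
(\alpha_{u,\gamma,i},(\delta y)_u)_u\neq1\iff\delta=1\text{ and }y=y_{u,\gamma,i}.
\end{equation}
By $(b)$, each $\alpha_{u,\gamma,i}$ may vary in a coset of a subspace of dimension at least $2Me$. So we can also arrange that, for each $u$, these $me$ classes are linearly independent modulo the image of $Y$.

\smallskip

$\bullet$ \emph{The auxiliary primes.} A prime of $E$ outside $S$ has a Frobenius element in $\Gal(E(\sqrt[p]{\V(E)})/E)=\Hom(\V(E),\mu_p)$. Fix a basis $f_1,\dots,f_c$ of $\Hom(\Sel,\mu_p)$. By Chebotarev's theorem choose primes $\q_{ij}$, split over $K$, such that the Frobenius of $\q_{ij}$
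\begin{itemize}
\item is $f_j$ on $\Sel$ and is trivial on $Y$;
\item is nontrivial on $z_{ij}$ and trivial on all the other elements $\delta z_{i'j'}$.
\end{itemize}
By Lemma \ref{dirichlet} choose $b_1,\dots,b_m\in E^\times$ such that $b_i$ is a $p$th power at $T_E$, satisfies $(\gamma b_i)_u=\alpha_{u,\gamma,i}$ for all $u$ and $\gamma$, and has divisor $\rr_i\prod_j\q_{ij}$ away from $S$, with $\rr_i$ split over $K$. We take all the $\q_{ij}$ and $\rr_i$ above distinct primes of $K$. The elements $b_1,\dots,b_m,y_1,\dots,y_M$ are independent.

Let $B$ be the span of the $\gamma b_i$. Put $E_B=E(\sqrt[p]B)$ and $W=\Gal(E_B/E)$. We will show that
\begin{equation}\label{goal}
c(E_B)=c.
\end{equation}
Put $F=E_B(\sqrt[p]{\Sel(E_B)})$ and $X=\Gal(F/E_B)$. The extension $F/E$ is Galois. The places above $U$ are undecomposed in $E_B/E$ and split completely in $F/E_B$. A decomposition group at one of them therefore gives a splitting $\Gal(F/E)=X\rtimes W$. Let $I$ be the augmentation ideal of $\F_p[W]$. The abelianization of $\Gal(F/E)$ is $X/IX\times W$.

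\smallskip

$\bullet$ \emph{The abelian part.} We claim that the Kummer group of this abelianization is $B\oplus\Sel$. It clearly contains $B\oplus\Sel$. Conversely, let $x\in E^\times/p$ become a $p$th power in $F$. Modulo $p$, its divisor is supported on $S$ and on the conjugates of the $\q_{ij}$ and $\rr_i$. Also, each $(\delta^{-1}x)_u$ lies in the span of the $\alpha_{u,\gamma,i}$. After multiplying $x$ by an element of $B$, we may assume that its order at every conjugate of every $\rr_i$ is divisible by $p$.

Apply the product formula to $x$ and $\delta y_{u,\gamma,i}$. The symbols at $T_E$ are trivial because $Y\subset\V_T(E)$. Those at the conjugates of the $\q_{ij}$ are trivial because the Frobenius elements are trivial on $Y$. Only the places above $U$ remain, and \eqref{dual} shows that the coefficient of $\alpha_{u,\gamma,i}$ in $(\delta^{-1}x)_u$ is zero. Thus $x$ is trivial above $U$.

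Next apply the product formula to $x$ and $\delta z_{ij}$. Only the place $\delta\q_{ij}$ can contribute, so the order of $x$ there is divisible by $p$. Hence $x\in\Sel$, which proves the claim.

The subgroup $W$ is a decomposition group above $U$, so it acts trivially on $\sqrt[p]{\Sel}$. Thus $X/IX=\Hom(\Sel,\mu_p)$, and the projection $X\rtimes W\to X/IX$ is the action on $\sqrt[p]{\Sel}$.

\smallskip

$\bullet$ \emph{The commutators.} An inertia group of $F/E$ at $\delta\q_{ij}$ has order $p$; let $\tau$ generate it, and let $\sigma$ be a Frobenius lift. As $\mu_p\subset E$, the elements $\sigma$ and $\tau$ commute. The image of $\tau$ in $X/IX\times W$ is $(0,w_{\delta,i})$. Here, after normalizing $\tau$, the $w_{\delta,i}$ form the basis of $W$ dual to the $\delta b_i$. The image of $\sigma$ in $X/IX$ is the conjugate $\delta f_j$. Computing the commutator in $(X/I^2X)\rtimes W$, we get
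$$(w_{\delta,i}-1)(\delta f_j)=0\quad\text{in }IX/I^2X.$$
For fixed $\delta$ and $i$, the $\delta f_j$ span $X/IX$. Hence $IX=I^2X$. As $I$ is nilpotent, $IX=0$. This proves \eqref{goal}.

\smallskip

$\bullet$ \emph{Absorbing the ramification.} Put $a=b_1\cdots b_m$, $K_1=K\{a,1\}$ and $E_1=K_1L\subset E_B$. Every conjugate of every $\q_{ij}$ and $\rr_i$ ramifies in $E_1/E$. So $b_2,\dots,b_m$ lie in $\V_T(E_1)$. By Lemma \ref{radical}, the elements $b_2,\dots,b_m,y_1,\dots,y_M$ are independent in $E_1$.

The places above $U$ are undecomposed in $E_B/E$, so the maps $\Sel(E)\to\Sel(E_1)\to\Sel(E_B)$ are injective. By \eqref{goal} and Lemma \ref{obs}$(ii)$, we get $c(E_1)=c$ and $h(E)=h(E_1)=h(E_B)$. Thus $b_2,\dots,b_m$ is a stable family for $K_1$.

Finally $K_1$ is $(M+1)$-good. For $(a)$ use $y_1,\dots,y_M,b_2$. For $(b)$ and $(c)$, multiply the inequalities for $K$ by $[K_1:K]\geq2$.
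\end{proof}

Starting from Proposition \ref{start} and iterating, we obtain:

\begin{coro}\label{long}
There is an integer $h$ such that, for every $m$, some field $K$ marked over $T_0$ has $h(KL)=h$ and has a stable family of length at least $m$.
\end{coro}

One member of a stable family can be spent to kill an obstruction.

\begin{lemm}\label{spend}
Let $b_1,\dots,b_m$ be a stable family for $K$. Put $K'=K\{b_1,1\}$ and $E'=K'L$. Then $K'/K$ is unramified outside $S$, we have $h(E')=h(E)$, and $b_2,\dots,b_m$ is a stable family for $K'$. For every finite $\F_p[\Gamma]$-module $Z$, the restriction $H^2_T(K,Z)\to H^2_T(K',Z)$ is zero.
\end{lemm}

\begin{proof}
The extension is unramified outside $S$ because $b_1\in\V(E)$. Lemma \ref{const} gives $h(E)\leq h(E')\leq h(E(\sqrt[p]B))=h(E)$, and Lemma \ref{radical} gives independence. For $Z=\F_p[\Gamma]$ the last assertion is Lemma \ref{const}$(ii)$, by Shapiro's lemma. A general $Z$ is a quotient of a free module, and we conclude by Lemma \ref{obs}$(i)$.
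\end{proof}

\section{Realization of virtually pro-$p$ groups}\label{s3}

\subsection{The embedding problem}

Take the data of Theorem \ref{thmB}, and let $L$ be the field cut out by $\bar\rho$. We may assume that $\mu_{2p}\subset L$: replace $\Gamma$ by $\Gamma'=\Gal(L(\mu_{2p})/k)$ and $G$ by $G\times_\Gamma\Gamma'$. This leaves $N$ unchanged, and the $\varphi_v$ lift canonically.

Let $K$ be marked over $T_0$. For $w\in T$ above $v\in T_0$, the \emph{local plan} $\varphi_w$ is the restriction of $\varphi_v$ to $G_{K_w}$. Let $Q\subset N$ be normal in $G$.

\begin{defi}
A \emph{solution modulo $Q$} over $K$ is a homomorphism $\rho:G_{K,S}\to G/Q$ lifting $\bar\rho$, together with elements $g_w\in G/Q$ for $w\in T$, such that $\rho|_{G_{K_w}}=g_w\varphi_wg_w^{-1}$ modulo $Q$.
\end{defi}

We do not require $\rho$ to be onto. Solutions restrict to admissible extensions of $K$.

\begin{lemm}\label{emb}
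Let $Q'\subset Q$ be normal in $G$, with $Q/Q'$ abelian and finitely generated. A solution modulo $Q$ defines a class in $H^2_T(K,Q/Q')$, which vanishes exactly when the solution lifts modulo $Q'$. This class is compatible with enlarging $Q'$ and with restriction. Any lift can be twisted by a cocycle representing any class of $H^1_T(K,Q/Q')$.
\end{lemm}

\begin{proof}
Choose a continuous set-theoretic lift $\tilde\rho$ of $\rho$ to $G/Q'$, and lifts $\tilde g_w$. Put
$$z(\sigma,\tau)=\tilde\rho(\sigma)\tilde\rho(\tau)\tilde\rho(\sigma\tau)^{-1},\qquad c_w(\sigma)=\tilde\rho(\sigma)\big(\tilde g_w\varphi_w(\sigma)\tilde g_w^{-1}\big)^{-1}.$$
Then $z|_{G_{K_w}}=dc_w$, so $(z,(c_w))$ is a $2$-cocycle of the cone. Changing the lifts changes it by an arbitrary coboundary, and it is zero exactly when the lifts form a solution. The compatibilities are clear. A $1$-cocycle of the cone is a pair $(\beta,(x_w))$, with $\beta$ a cocycle and $\beta|_{G_{K_w}}=dx_w$. It sends a lift $(\tilde\rho,(\tilde g_w))$ to $(\beta\tilde\rho,(x_w^{-1}\tilde g_w))$.
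\end{proof}

\subsection{Lifting without further base change}

A solution modulo a subgroup of $P_2$ induces a homomorphism $\chi:G_{E,S}\to\bar N$. We call it the \emph{first layer} of the solution.

\begin{prop}\label{newton}
Suppose given a solution modulo $[N,P_2]$ over $K$, with first layer $\chi$, such that
\begin{equation}\label{cup}
H^1_T(E,\Z_p)\to H^2_T(E,\bar N),\qquad x\mapsto\chi\cup x,
\end{equation}
is onto. Then there is a solution $\rho:G_{K,S}\to G$ with the same first layer.
\end{prop}

\begin{proof}
Let $I$ be the kernel of $\Z_p[G/P_2]\to\Z_p[\Gamma]$, and put $\Lambda=\Z_p[G/P_2]/I^2$. The given solution makes
$$0\to I\Lambda\to\Lambda\to\Z_p[\Gamma]\to0$$
a sequence of $G_{K,S}$-modules. It is induced from the sequence of $G_{E,S}$-modules $0\to J/J^2\to\Z_p[\bar N]/J^2\to\Z_p\to0$, where $J$ is the augmentation ideal and $J/J^2=\bar N$. By Shapiro's lemma, its connecting map $H^1_T(K,\Z_p[\Gamma])\to H^2_T(K,I\Lambda)$ is \eqref{cup} up to sign. So this map is onto.

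Let $X$ be a finitely generated $\Lambda$-module. A surjection $\Lambda^r\to X$ maps the finite module $(I\Lambda)^r$ onto $IX$. By Lemma \ref{obs}$(i)$, the connecting map $H^1_T(K,X/IX)\to H^2_T(K,IX)$ is also onto. Hence
\begin{equation}\label{inj}
H^2_T(K,X)\to H^2_T(K,X/IX)\quad\text{is injective.}
\end{equation}

Let $n\geq2$ and $X=P_n/[N,P_{n+1}]$. Work modulo $[N,P_{n+1}]$, so that $P_{n+1}$ is central in $N$. For $y\in P_n$, the map $x\mapsto[x,y]$ is then a homomorphism from $N$ to the centre, and $[x,y]^p=[x,y^p]=1$. So it kills $P_2$. It follows that $X$ is abelian, that $P_2$ acts trivially on it, and that $I^2X=0$. Thus $X$ is a $\Lambda$-module, with $X/IX=P_n/[N,P_n]$. It is finitely generated because $P_n$ is open in $N$.

Suppose that $s_n$ is a solution modulo $[N,P_n]$ that agrees with the given one modulo $P_2$. Let $\bar s_n$ be its reduction modulo $P_n$. The obstruction to lifting $\bar s_n$ modulo $[N,P_{n+1}]$ lies in $H^2_T(K,X)$. Its image in $H^2_T(K,X/IX)$ is zero, because $s_n$ exists. By \eqref{inj} the obstruction itself is zero, so $\bar s_n$ has a lift $s_{n+1}$ modulo $[N,P_{n+1}]$.

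The solution $s_{n+1}$ need not lift $s_n$, but $\bar s_{n+1}$ lifts $\bar s_n$. The limit of the $\bar s_n$ is the required solution.
\end{proof}

\subsection{The result}

Let $N_0/[N,N]$ be the torsion subgroup of $N^{ab}$. We first prove the theorem when a lift modulo $N_0$ is given.

\begin{prop}\label{machine}
Suppose that $\bar\rho$ lifts to a homomorphism $\rho_0:G_k\to G/N_0$ whose restriction at each $v\in T_0$ is conjugate to $\varphi_v$ modulo $N_0$. Then the conclusion of Theorem \ref{thmB} holds. In particular, it holds whenever $N^{ab}$ is finite.
\end{prop}

\begin{proof}
Let $h$ be as in Corollary \ref{long}. Let $p^l$ kill $N_0/[N,N]$, and put
$$d=\dim\bar N,\qquad s=h(d+1)+d+1.$$
Choose $K$ marked over $T_0$, with $h(E)=h$ and with a stable family of length at least $l+1+h+ds$.

\smallskip

$\bullet$ \emph{A solution modulo $[N,N]$.} The restriction of $\rho_0$ to $G_E$ takes values in the free $\Z_p$-module $N/N_0$, so it is unramified outside $p$. Thus $\rho_0$ gives a solution modulo $N_0$ over $K$. The group $N_0/[N,N]$ has a filtration of length $l$ whose quotients are $\F_p[\Gamma]$-modules. Applying Lemmas \ref{emb} and \ref{spend} $l$ times, we get a solution modulo $[N,N]$ over an admissible extension.

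Rename this extension $K$. We still have $h(E)=h$, and we have a stable family beginning with $b_0,b_1,\dots,b_{h+ds}$. Put $K'=K\{b_0,1\}$ and $E'=K'L$. Let $\chi_0:G_{E',S}\to\bar N$ be the first layer of our solution over $K'$.

\smallskip

$\bullet$ \emph{Many twists.} View $b_1,\dots,b_{h+ds}$ as classes in $H^1(G_{E,S},\F_p)$. They vanish above $T$, so they lift to $H^1_T(E,\F_p)$. By Lemma \ref{obs}$(iii)$, their span contains $ds$ linearly independent classes $\psi_{ji}$ ($1\leq j\leq s$, $1\leq i\leq d$) that come from $H^1_T(E,\Z_p)$. By Lemma \ref{radical}, the conjugates $\gamma\psi_{ji}$ are linearly independent in $H^1(G_{E',S},\F_p)$. Let $B_j$ be the span there of those with first index $j$.

Fix a surjection $\Z_p[\Gamma]^d\to N^{ab}$. Integral lifts of $\psi_{j1},\dots,\psi_{jd}$ give a class in $H^1_T(E,\Z_p)^d=H^1_T(K,\Z_p[\Gamma]^d)$. Twist our solution by the image of this class in $H^1_T(K,N^{ab})$. Over $K'$ the twist has first layer $\chi_0+\chi_j$. Here $\chi_j$ is the composite $G_{E',S}\to\F_p[\Gamma]^d\to\bar N$, and the coordinates of the first arrow are the $\gamma\psi_{ji}$. Both arrows are onto, so the transpose $\chi_j^*$ embeds $\bar N^*$ in $B_j$.

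The group $[N,N]/[N,P_2]$ is a finite $\F_p[\Gamma]$-module. By Lemma \ref{spend}, each of the $s$ twists lifts over $K'$ to a solution modulo $[N,P_2]$.

\smallskip

$\bullet$ \emph{Choice of a twist.} Put $Y=H^2_T(E',\F_p)$, which has dimension $h$. Consider the transpose of cup product,
$$\kappa:H^1(G_{E',S},\F_p)\otimes Y^*\to H^1_T(E',\F_p)^*,\qquad\kappa(\psi\otimes\eta)(x)=\eta(\psi\cup x).$$
The members of our family other than $b_0$ form a stable family for $K'$. So Lemma \ref{const}$(i)$ shows that $\kappa$ is injective on $(B_1\oplus\dots\oplus B_s)\otimes Y^*$.

Let $D\subset H^1_T(E',\F_p)^*$ be the annihilator of the image of $H^1_T(E',\Z_p)$. By Lemma \ref{obs}$(iii)$, $\dim D\leq h$. Put $B_0=\chi_0^*(\bar N^*)$ and $D'=D+\kappa(B_0\otimes Y^*)$. Then $\dim B_0\leq d$ and $\dim D'\leq h(d+1)$. A subspace of dimension $n$ meets at most $n$ summands of a direct sum nontrivially. By the choice of $s$, there is $j\geq1$ with
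$$B_j\cap B_0=0\qquad\text{and}\qquad\kappa(B_j\otimes Y^*)\cap D'=0.$$

Put $\chi=\chi_0+\chi_j$. The first equality shows that $\chi^*$ is injective, so $\chi$ is onto. Now let $z\in\bar N^*\otimes Y^*$ satisfy $\kappa((\chi^*\otimes1)z)\in D$. Then $\kappa((\chi_j^*\otimes1)z)\in D'$, and the second equality gives $z=0$. Dually, the map \eqref{cup} for $E'$ and $\chi$ is onto.

Proposition \ref{newton} gives a solution $\rho:G_{K',S}\to G$ with first layer $\chi$. Since $\chi$ maps onto the Frattini quotient $\bar N$, we have $\rho(G_{E',S})=N$. Hence $\rho$ is onto. As $K'$ is marked over $T_0$, properties $(i)$ and $(ii)$ hold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
We obtain the lift $\rho_0$, after a base change, from an auxiliary problem whose kernel has finite abelianization.

Put $A=N/N_0$, $G_0=G/N_0$ and $A'=e^{-1}A\subset A\otimes\Q_p$. The class of $G_0$ in $H^2(\Gamma,A)$ is killed by $e$, so it vanishes in $H^2(\Gamma,A')$. Thus $G_0$ embeds as an open subgroup of $A'\rtimes\Gamma$, compatibly with the maps to $\Gamma$. Let $\mathcal O=\Z_p[\zeta_p]$, on which $\Gamma$ acts trivially and $\langle\zeta_p\rangle$ acts by multiplication. Put
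$$G^\sharp=(A'\otimes_{\Z_p}\mathcal O)\rtimes(\langle\zeta_p\rangle\times\Gamma)\supset A'\rtimes\Gamma\supset G_0.$$
The kernel of $G^\sharp\to\Gamma$ is a finitely generated pro-$p$ group. Its abelianization is finite, because $\mathcal O/(\zeta_p-1)$ is finite.

A $\Z_p$-linear retraction $\mathcal O\to\Z_p$ gives a retraction $(A'\otimes\mathcal O)\rtimes\Gamma\to A'\rtimes\Gamma$. Let $H$ be the preimage of $G_0$. Then $H$ is open in $G^\sharp$, and we have a retraction $\pi:H\to G_0$ over $\Gamma$.

Let $\varphi_v^\sharp$ be the composite of $\varphi_v$ with $G\to G_0\subset G^\sharp$. Proposition \ref{machine}, applied to $G^\sharp$ and the $\varphi_v^\sharp$, gives a surjection $\rho^\sharp:G_{K^\sharp}\to G^\sharp$. Let $k'$ be the fixed field of $(\rho^\sharp)^{-1}(H)$. It is a number field, and $\bar\rho(G_{k'})=\Gamma$.

Let $v\in T_0$, and take the place of $K^\sharp$ given by property $(i)$. Since $\rho^\sharp$ is onto, we can choose the decomposition group at this place so that $\rho^\sharp$ restricts to $\varphi_v^\sharp$ exactly. This decomposition group lies in $G_{k'}$. It therefore defines a place $v'$ of $k'$ with $k'_{v'}=k_v$, at which $\rho_0:=\pi\circ\rho^\sharp|_{G_{k'}}$ restricts to $\varphi_v$ modulo $N_0$.

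Now apply Proposition \ref{machine} to $G$ over $k'$, with the places $v'$ and the lift $\rho_0$.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $N$ be an open normal pro-$p$ subgroup of $G$. It is finitely generated. Realize the finite group $G/N$ over some number field $k$, and apply Theorem \ref{thmB} with $T_0=\emptyset$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Let $N$ be an open normal pro-$p$ subgroup of $G$, with fixed field $F_1$, and put $\Gamma=G/N$. As $F_1^\times/p$ is finite, $N$ is finitely generated by local class field theory.

Choose a number field dense in $F_1$, and let $L\subset F_1$ be the compositum of its $\Gamma$-conjugates. Then $\Gamma$ acts faithfully on $L$, and taking traces shows that $k=L^\Gamma$ is dense in $F$. Let $v$ be the place of $k$ with $k_v=F$. The projection $\varphi_v:G_F\to G$ lifts the restriction of $\bar\rho:G_k\to\Gal(L/k)$. Apply Theorem \ref{thmB} with $T_0=\{v\}$, and let $K_\infty$ be the field cut out by $\rho$. The map $\rho|_{G_{K_w}}$ is conjugate to $\varphi_v$, so it cuts out $F_\infty$ and has image $G$.
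\end{proof}

\begin{rema}
Abelian groups show the limits of these statements. A $\Z_p^d$-extension of $K$ exists only if $d\leq[K:\Q]$, so no single field works for all $G$ in Theorem \ref{thmA}. A $\Z_p$-extension ramifies at some place above $p$, so ramification at $p$ must be allowed. For the same reason, Theorem \ref{thmB}$(i)$ cannot be required at every place above $v$, as it can for finite groups \cite{MB}: take $k=\Q$, $v=p$, $G=\Z_p$ and $\varphi_v$ trivial.
\end{rema}

\end{document}
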